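# Period determinants of irregular connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an integrable connection on a smooth quasi-projective variety over $k\subset\mathbb C$, with a Betti structure over $F\subset\mathbb C$ that is compatible with its Stokes filtrations. The dimension and the singularities at infinity are arbitrary.

- We write the determinant of the periods of $E$, in $\mathbb C^\times/k^\times F^\times$, as a finite product of explicit local factors. Such formulas were known for curves (Bloch–Deligne–Esnault, Beilinson) and for regular connections (Saito–Terasoma).
- We deduce that this determinant depends only on the rank, on $\det E$ and on formal data at finitely many boundary points. In particular it does not depend on the Stokes matrices.
- We compute how it changes when $E$ is twisted by a connection without singularities.

The local factors are attached to the critical points of Lefschetz pencils (cf. Theorem 0.1).

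**Table of contents**

0. Introduction
   - 0.1 Summary of the results
   - 0.2 Definitions and outline of the paper
1. Betti structures and nearby cycles
2. Critical arcs
3. Proof of Proposition 0.1
4. Proof of Theorem 0.1

## 0. Introduction

### 0.1 Summary of the results

Fix subfields $k,F$ of $\mathbb C$. A *period space* is a finite-dimensional complex vector space $V$ with a $k$-form and an $F$-form. We denote by $[V]$ the determinant of the matrix expressing a $k$-basis in terms of an $F$-basis. All identities between such numbers are meant in $\mathbb C^\times/k^\times F^\times$.

Let $U$ be a smooth quasi-projective $k$-variety of pure dimension $n$, and let $E$ be a period connection on $U$ (cf. subsection 0.2). Its de Rham cohomology groups are period spaces. Put
$$P(U,E)=\prod_l\,[H^l(U,E)]^{(-1)^l}.$$

For curves, Deligne [De] asked whether $P(U,E)$ is a product of local factors, like the constant in the functional equation of an $L$-function. After the special cases in [Te] and [BE], this was answered by Bloch, Deligne and Esnault [BDE] in virtual rank zero, and by Beilinson [Be3] in general. In higher dimension, Saito and Terasoma [ST] proved a product formula for connections with regular singularities.

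Hien [Hi] defined the period determinant of irregular connections in all dimensions, with a view to extending their work. The higher-dimensional problem is also among the questions posed in the introduction of [Be3]. Betti and de Rham $\varepsilon$-factors have been constructed separately in all dimensions ([Be2], [Pa]), but without a comparison that would compute $P(U,E)$.

Choose a good compactification $(X,D)$ of $U$. For a smooth subvariety $S\subset X$, write $P(S)$ and $\chi(S,E)$ for the period determinant and the de Rham Euler characteristic of $E|_{U\cap S}$.

Let $f$ be an admissible pencil on $X$, with polar divisor $X'$ and axis $X''$. Put $Y=X\setminus X'$ and $Y'=X'\setminus X''$. Let $Cr(f)$ be the finite set of closed points of $Y$ at which the restriction of $f$ to a stratum of $(X,D)$ is critical. Above each $o\in Cr(f)$ lie finitely many *critical arcs* $\gamma$. They are the critical points, for large $t$, of the functions $\varphi-tf$, where $\varphi$ is a formal exponent of $E$. We set
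$$\varepsilon_o=\Big[\bigoplus_{\gamma}E_\gamma\Big]\;\prod_\gamma\left\{\Big(\frac{(2\pi)^{(n-|J_\gamma|)/2}}{e^{c_\gamma}\sqrt{h_\gamma}}\Big)^{r_\gamma}\prod_{j\in J_\gamma}\det\Gamma^*(A_{\gamma,j})\right\},\tag{0.1}$$
where $\gamma$ runs over the arcs above $o$ and
$$\Gamma^*(\alpha)=(e^{2\pi\mathrm i\alpha}-1)\Gamma(\alpha)=\frac{2\pi\mathrm i\,e^{\pi\mathrm i\alpha}}{\Gamma(1-\alpha)}.$$
Here $E_\gamma$ is a Stokes-graded piece of $E$ along $\gamma$, of dimension $r_\gamma$. The number $h_\gamma$ is a Hessian, $c_\gamma$ is a coefficient of $f$ along $\gamma$, and the $A_{\gamma,j}$ are residues. All are defined in subsection 0.2.

**Proposition 0.1.** *For an admissible pencil $f$,*
$$\frac{P(Y)}{P(Y')}=\prod_{o\in Cr(f)}\varepsilon_o^{(-1)^n}.$$

Now take sections $s_0,\dots,s_n$ of a very ample line bundle, defined over $k$. Put $X_n=X$ and $X_{d-1}=X_d\cap\{s_d=0\}$. For a general choice, $X_{-1}=\emptyset$ and $f_d=s_{d-1}/s_d$ is an admissible pencil on $X_d$ for $d\ge1$.

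For $o\in Cr(f_d)$ let $\varepsilon_o$ be the factor (0.1) formed on $X_d$. Let $Cr(f_0)$ be the set of closed points of $X_0$, with $\varepsilon_o=[H^0(o,E)]$. Let $\mu_o$ be the rank of $E$ plus the sum of its irregularities along the components of $D$ through $o$.

**Theorem 0.1.** *For every period connection $E$ on $U$,*
$$P(U,E)=(2\pi\mathrm i)^{w}\prod_{d=0}^n\ \prod_{o\in Cr(f_d)}\varepsilon_o^{\,(-1)^d(n-d+1)},$$
*where*
$$w=\sum_{d=0}^n(-1)^d\binom{n-d+1}{2}\sum_{o\in Cr(f_d)}[k(o):k]\,\mu_o .$$

For a period connection $V$ on $X$ and a closed point $o$, choose a generator of the $k(o)$-line $\det V|_o$. At each complex point above $o$, divide it by an $F$-rational generator. Let $\nu_o(V)$ be the product of these ratios.

**Corollary 0.1.** *(i) Let $E,E'$ be good on $(X,D)$ and of equal rank, with $\det E\cong\det E'$ as period connections. Choose the $f_d$ admissible for both. Suppose that at each point of $D\cap\bigcup_d Cr(f_d)$ their formal completions are isomorphic over $k$, compatibly with the $F$-structures on the Stokes-graded local systems. Then $P(U,E)=P(U,E')$.*

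*(ii) If $V$ is a period connection of rank $s$ on $X$, then*
$$P(U,E\otimes V)=P(U,E)^s\prod_{d}\prod_{o\in Cr(f_d)}\nu_o(V)^{(-1)^d(n-d+1)\mu_o}.$$

Part (ii) is a period analogue of the $\ell$-adic twist formula in [UYZ].

Theorem 0.1 gives the numerical product formula in every dimension, for Stokes-compatible Betti structures and with pencils as auxiliary data. For curves, [Be3] also allows arbitrary rational one-forms and more general Betti structures. We do not treat these, nor the refinement to $K$-theory spectra proposed there.

### 0.2 Definitions and outline of the paper

*Good compactifications.* Let $X$ be smooth and projective over $k$, and let $D=X\setminus U=\bigcup D_i$ have simple normal crossings. Put $D_I=\bigcap_{i\in I}D_i$ and $D_\emptyset=X$. At $x\in X(\mathbb C)$ take coordinates $u=(z,y)$, where the $z_i$, $i\in I$, define the components through $x$.

We call $(X,D)$ *good* for $E$ if at every $x$ there are an integer $\kappa\ge1$ and a decomposition
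$$E\otimes\mathbb C[[z^{1/\kappa},y]][z^{-1}]=\bigoplus_\varphi E_\varphi,\qquad \nabla|_{E_\varphi}=d+d\varphi+\sum_{i\in I}A_i\frac{dz_i}{z_i}.\tag{0.2}$$
The second formula holds in a suitable basis, with constant commuting matrices $A_i$. The exponents $\varphi$ are normalized to contain no holomorphic monomials. We require:

**(G)** Every nonzero exponent, and every difference of two distinct exponents, is a unit times $z^{-m}$, with $0\ne m\in\mathbb Q_{\ge0}^I$.

Good compactifications exist by the theorem of Kedlaya and Mochizuki ([Mo1]; see [Ke] for arbitrary $k$). Goodness passes to subvarieties transversal to all the $D_I$.

Write $r_\varphi$ for the rank of $E_\varphi$ and $m=m(\varphi)$ for the pole order of $\varphi$, with $m(0)=0$. Put $|m|=\sum m_i$, $I_\varphi=\{i:m_i>0\}$ and $J_\varphi=I\setminus I_\varphi$. The irregularity along $D_i$ is $\sum_\varphi r_\varphi m_i(\varphi)$. It is locally constant on $D_i$.

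If $j\in J_\varphi$, multiplying $z_j^{1/\kappa}$ by a $\kappa$-th root of unity changes $\varphi$ by a series vanishing on $z_j=0$. By (G) this series is zero. Hence $E_\varphi$ descends to the ring in which only the $z_i$ with $i\in I_\varphi$ have roots. Since regularity descends, it has a normal form (0.2) over that ring, and we use this one.

For $j\in J_\varphi$ the eigenvalues of $A_j$ are then defined modulo $\mathbb Z$. They lie in $\bar k$, since $\mathrm{Aut}(\mathbb C/k)$ moves their classes in finite orbits. We normalize them to lie in a fixed Galois-stable set $\Sigma\ni0$ of representatives of $\bar k/\mathbb Z$. Such a set exists because distinct conjugates never differ by an integer.

*Period connections.* A *period connection* is an integrable connection $E$ over $k$, together with an $F$-form of its local system $\mathcal L$ for which the Stokes filtrations on a good compactification are defined over $F$. This is a good $F$-structure in the terminology of [Mo2].

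By [Hi] and [Mo2], $H^*(U,E)$ is the cohomology of the sheaf $\mathcal L^{\le0}$ of moderate flat sections on the real blow-up of $X$ along $D$. It is dual to rapid decay homology, and this defines its $F$-form.

For a function $g$ we write $\mathcal E^g=(\mathcal O,d+dg)$, with $F$-form spanned by $e^{-g}$.

*Formal flat sections.* Let $G$ be a germ of meromorphic connection at $\tau=0$ with a good $F$-structure, and let $q\in\tau^{-1}\mathbb C[\tau^{-1}]$. Denote by $\Psi_q(G)$ the space of flat finite sums
$$e^{-q}\sum_{\alpha,l}\tau^\alpha(\log\tau)^l g_{\alpha,l},\qquad g_{\alpha,l}\in G\otimes\mathbb C((\tau)).$$
Take $\log\tau$ real for $\tau>0$. The Hukuhara–Turrittin theorem identifies $\Psi_q(G)$ with a graded piece of the Stokes filtration in the direction $\arg\tau=0$. So it has an $F$-form.

Automorphisms of $\mathbb C$ act on $q$, $\alpha$ and $g_{\alpha,l}$. Suppose a finite family of pairs $(G,q)$ is defined over $\bar k$ and permuted by $\mathrm{Aut}(\mathbb C/k)$. Then the invariants are a $k$-form of $\bigoplus\Psi_q(G)$, which is thus a period space.

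*Admissible pencils.* Let $M$ be the direct image of $E$ on $X$, a holonomic $\mathcal D$-module. Let $f=s'/s$, where $s,s'$ are sections over $k$ of an ample line bundle. Put $X'=\{s=0\}$ and $X''=\{s=s'=0\}$. We call $f$ *admissible* if:

**(P1)** $X'$ and $X''$ are smooth of codimensions 1 and 2, transversal to all $D_I$, and non-characteristic for $M$.

**(P2)** The critical points of $f$ on each $D_I\cap Y$ are nondegenerate and lie on no $D_i$ with $i\notin I$.

Every point of a zero-dimensional $D_I$ counts as critical. General pencils in a very ample system are admissible by Bertini's theorem.

*Critical arcs.* At $o\in Cr(f)$ choose coordinates $(z,y)$ in $\mathcal O_{X,o}$. By (P2) we may arrange that $\partial f/\partial z_i(o)=1$ for all $i\in I$. Let $x$ be a complex point above $o$, and let $\varphi$ be an exponent at $x$. Put
$$\Phi=\varphi-tf,\qquad v=\big((z_i)_{i\in I_\varphi},\,y\big).$$

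A *critical arc* is a triple $\gamma=(x,\varphi,a)$, where $a$ solves $\partial\Phi/\partial v=0$ on $\{z_j=0,\ j\in J_\varphi\}$. More precisely, $a$ assigns Puiseux series in $t^{-1}$ without constant term to $y$ and to the $z_i^{1/\kappa}$, $i\in I_\varphi$, the latter being nonzero. We identify triples that differ by the action of $\kappa$-th roots of unity on these $z_i^{1/\kappa}$. We put:

- $r_\gamma=r_\varphi$ and $J_\gamma=J_\varphi$, and $A_{\gamma,j}=A_j$ on $E_\varphi$.
- $c_\gamma$ is the coefficient of $t^{-1}$ in $f(a)$.
- $h_\gamma$ is the leading coefficient of $\det(-\partial^2\Phi/\partial v^2)(a)$.
- $q_\gamma$ is the polar part of $\Phi(a)$, that is, the sum of its terms of positive degree in $t$.

Write $t=\tau^{-N}$, with $N$ sufficiently divisible. Let $\tilde a$ be obtained from the $u$-coordinates of $a$ by dropping all terms $o(t^{-1})$. Let $p_\gamma$ be the algebraic arc in $U$ given by $v=\tilde a$ and $z_j=t^{-1}$ for $j\in J_\gamma$. Define
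$$E_\gamma=\Psi_\theta(p_\gamma^*E),\qquad \theta=\text{the polar part of }\varphi\circ p_\gamma .$$
The arcs above $o$ are finite in number (Lemma 2.1) and are permuted by $\mathrm{Aut}(\mathbb C/k)$. So $\bigoplus E_\gamma$ is a period space, and (0.1) is defined.

*Outline.* We deform $E$ to $E\otimes\mathcal E^{-tf}$. The period determinant of the deformation is an elementary function of $t$, and we compute its constant at both ends. At $t=0$ we find $P(Y)/P(Y')$. At $t=\infty$ the cohomology localizes on small polydiscs around the critical arcs, where only Gauss and Gamma integrals remain.

On curves, comparing the two ends is the Fourier transform method of Deligne and Laumon ([La], [BDE]). Reading off a determinant from the free term of its Witten deformation is also a technique of [BFK]. In dimension one, blow-ups at the stationary points are used to compute local Fourier transforms in [Sa1] and [AS]. Induction by Lefschetz pencils is used in [ST]. The new step is the localization in several variables, including the crossings of $D$.

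Section 1 collects the results we quote. Section 2 counts the critical arcs and constructs the polydiscs. Section 3 proves Proposition 0.1, and Section 4 proves Theorem 0.1 and its corollary.

## 1. Betti structures and nearby cycles

### 1.1 Betti structures

For a smooth quasi-projective complex variety $S$, Mochizuki [Mo2, Chapters 6–9] constructs an abelian category $\mathrm{Hol}(S,F)$ of algebraic holonomic $\mathcal D$-modules with Betti structure. We use the following properties.

**(B1)** The forgetful functor to $\mathcal D$-modules is exact and faithful. The derived categories carry the six operations, lifting those on $\mathcal D$-modules.

**(B2)** The objects whose $\mathcal D$-module is a connection are the connections with a good $F$-structure. On these, pull-back and tensor product are the usual ones. The direct image to a point is cohomology with the $F$-form of subsection 0.2.

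We normalize shifts so that a connection behaves like a local system in degree zero.

The operations on $\mathcal D$-modules commute with automorphisms of $\mathbb C$. So, for data defined over $k$, cohomology groups are period spaces and $P$ is multiplicative in distinguished triangles. For example, if $S'$ is a smooth divisor in $S$, the residue sequence gives
$$P(S)=P(S\setminus S')\,P(S')\,(2\pi\mathrm i)^{\chi(S',E)}.\tag{1.1}$$

### 1.2 Nearby cycles

Let $\tau$ be a function on $S$. There is an exact nearby cycle functor $\Psi$ from $\mathrm{Hol}(\{\tau\ne0\},F)$ to objects supported on $\tau=0$. Its underlying $\mathcal D$-module is $\bigoplus_{\alpha\in\mathbb C/\mathbb Z}\mathrm{gr}_V^\alpha$, where $V$ is the Kashiwara–Malgrange filtration.

The unipotent part $\psi$ is Beilinson's functor [Be1], which is built from the operations in (B1). The whole functor is $\Psi(\cdot)=\bigoplus_L\psi(\cdot\otimes\tau^*L)$, where $L$ runs over the irreducible $F$-local systems on $\mathbb G_m$ with their regular connections. The eigenlines of $L\otimes\mathbb C$ are trivialized by any nonzero $F$-linear form on the fibre at $1$.

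We need the following properties (cf. [Mo2] and [Sa2, Chapter 14]).

**(N1)** $\Psi$ commutes with open restriction, with projective direct images, and with tensoring by a connection that extends across $\tau=0$. It sends the pull-back of an object $K$ under $S_0\times\mathbb G_m\to S_0$ to $K$.

**(N2)** The underlying $\mathcal D$-module depends only on the formal completion along $\tau=0$.

**(N3)** Suppose $\tau$ is a coordinate and $G$ is a meromorphic connection that is good along $\tau=0$. Then $\Psi G$ is a connection. Its fibre at a point, with its $F$-form, is $\Psi_0$ of the restriction of $G$ to a transversal curve parametrized by $\tau$.

**Lemma 1.1.** *Let $G$ be a period connection on $\mathbb G_m=\mathrm{Spec}\,k[t^{\pm1}]$, regular at $t=0$. Let $G'$ be its germ at infinity in the coordinate $\tau$, where $t=\tau^{-N}$. Suppose $\sum_q\dim\Psi_q(G')=\mathrm{rk}\,G$. Then*
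$$[\Psi_0(G)]=\Big[\bigoplus_q\Psi_q(G')\Big],$$
*where the left side is formed at $t=0$.*

**Proof.** The wedge product identifies $\det\bigoplus_q\Psi_q(G')$ with the line of formal flat sections of $\det G'$. This identification commutes with $\mathrm{Aut}(\mathbb C/k)$.

It also respects the $F$-forms. Take an $F$-basis of flat sections adapted to the Stokes filtration. In a sectorial trivialization it differs from its graded parts by a unipotent matrix, which does not affect the wedge product. The same applies at $t=0$, so we may assume that $G$ has rank one.

Then $G$ has a global generator $b$ over $k$, with $\nabla b=(d\ell+\beta\,dt/t)\,b$. Here $\beta\in k$, and $\ell\in k[t^{\pm1}]$ has no constant term. The $F$-form is spanned by $C^{-1}t^{-\beta}e^{-\ell}b$ for some constant $C$. The formal expansion of $t^{-\beta}e^{-\ell}b$ is $k$-rational at both ends. Hence both sides equal $C$. ∎

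## 2. Critical arcs

Orders of magnitude below refer to the valuation of Puiseux series as $t\to\infty$.

### 2.1 The number of arcs

**Lemma 2.1.** *If $x$ lies above $o\in Cr(f)$, the critical arcs at $x$ satisfy $\sum r_\gamma=\mu_o$. For a given $\varphi$, a solution $a$ is determined by the leading terms of the $z_i^{1/\kappa}$, $i\in I_\varphi$.*

**Proof.** If $\varphi=0$, the only solution is $y=0$, by (P2). Otherwise write $\varphi=b\,z^{-m}$ with $b$ a unit, and put $\delta=t^{-1/(1+|m|)}$. Thus $\delta^{-|m|}=t\delta$.

For $i\in I_\varphi$, the equation $z_i\partial_i\Phi=0$ reads
$$m_i\varphi\,(1+o(1))=-tz_i\,(1+o(1)).\tag{2.1}$$
So these $z_i$ all have the same order, which must be that of $\delta$. The equations $\partial_y\Phi=0$ and the invertibility of $f_{yy}(x)$ then give $y=O(\delta)$.

Substitute $z_i^{1/\kappa}=\delta^{1/\kappa}\omega_i$ and $y=\delta\eta$, and divide the equations by $t\delta$. At $\delta=0$ the first group becomes
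$$\omega_i^\kappa\prod_l\omega_l^{\kappa m_l}=-m_ib(x),\qquad i\in I_\varphi .$$
The exponent matrix has determinant $\kappa^{|I_\varphi|}(1+|m|)$. So there are that many solutions, all simple. The second group becomes an invertible linear system for $\eta$. By Hensel's lemma each solution lifts uniquely.

The roots of unity act freely on the pairs $(\varphi,a)$ with given $I_\varphi$, and the group has order $\kappa^{|I_\varphi|}$. Therefore
$$\sum r_\gamma=\sum_\varphi r_\varphi(1+|m(\varphi)|)=\mu_o.\qquad ∎$$

**Lemma 2.2.** *Summing over all critical arcs,*
$$\chi(Y,E)-\chi(Y',E)=(-1)^n\sum_\gamma r_\gamma .$$

**Proof.** Let $r=\mathrm{rk}\,E$. We compute the Euler characteristic of $\mathcal L^{\le0}$ on the fibre of the real blow-up above a point lying on exactly the $D_i$ with $i\in I$. This fibre is the torus $(S^1)^I$. For $I=\emptyset$ the answer is $r$.

Suppose $I\ne\emptyset$, and pass to the $\kappa$-fold cover in each variable. The exponent $0$ contributes a multiple of the Euler characteristic of a torus, which is zero. For $\varphi\ne0$, the directions in which $e^{-\varphi}$ is moderate form a disjoint union of products of an open interval with a torus of dimension $|I|-1$. These contribute zero if $|I|\ge2$. If $I=\{i\}$ there are $\kappa m_i$ intervals.

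So the answer is minus the irregularity $\mathrm{irr}_i$ for $I=\{i\}$, and zero for $|I|\ge2$. As a constructible function on $X$, it equals
$$\sum_I(-1)^{|I|}\mu_I\,\mathbf 1_{D_I},\qquad \mu_I=r+\sum_{i\in I}\mathrm{irr}_i .$$
Applying the same computation to $(X,D\cup X')$ and to $X'$, we see that $\chi(Y,E)$ and $\chi(Y',E)$ are the Euler integrals of this function over $Y$ and $Y'$.

Let $S$ be a connected component of $D_I(\mathbb C)$. The Lefschetz pencil formula gives
$$\chi(S\cap Y)-\chi(S\cap Y')=(-1)^{n-|I|}\,\#\{\text{critical points of }f|_{S\cap Y}\}.$$
Multiply by $(-1)^{|I|}\mu_I$, sum over all $S$, and use Lemma 2.1. ∎

### 2.2 The polydisc of an arc

Fix $\gamma=(x,\varphi,a)$, and write $J=J_\gamma$. Assign to each coordinate a radius $\rho$, which is a positive power of $\tau$:

| Coordinate | Radius $\rho$ |
|---|---|
| $z_j$, $j\in J$ | $t^{-1}$ |
| $z_i$, $i\in I_\varphi$ | $(\delta/t)^{1/2}$ |
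| $y$ | $t^{-1/2}$ |

Introduce variables $\xi$ by $u=\tilde a+\rho\,\xi$, coordinate by coordinate. Write $\xi'$ for those corresponding to $v$. The *polydisc* $B_\gamma$ is the set of Puiseux points centred at $x$ with $\xi=O(1)$.

For $i\in I_\varphi$ the radius is $o(\delta)$. So $z_i$ has constant leading term on $B_\gamma$, and $a$ determines a branch of $z_i^{1/\kappa}$ there.

**Lemma 2.3.** *There is a quadratic form $Q$, of determinant $h_\gamma\ne0$, such that*
$$\Phi=\Phi(a)+g(\xi)\quad\text{modulo }\tau\,\mathbb C[\xi][[\tau]],\qquad g(\xi)=-\sum_{j\in J}\xi_j-\tfrac12Q(\xi').$$

**Proof.** Replacing $\tilde a$ by $a$ translates $\xi$ by $o(1)$, so we may expand at $a$. For $\varphi=0$ the claim is Taylor's formula for $f$.

Otherwise put $\Lambda=t\delta$, which is the order of $\varphi(a)$. We have $1=o(\Lambda)$ and $\Lambda=o(t)$. Consider a Taylor monomial of degrees $l_1,l_2,l_3$ in the variables belonging to $I_\varphi$, to $y$ and to $J$. Its coefficients in $\varphi$ and in $tf$ are, respectively,
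$$O\big(\Lambda^{1-l_1/2}\,t^{-l_2/2-l_3}\big)\qquad\text{and}\qquad O\big(\delta^{l_1/2}\,t^{1-l_1/2-l_2/2-l_3}\big).$$
The terms linear in $\xi'$ cancel because $a$ is critical. Apart from the constant, only three kinds of terms can survive as $t\to\infty$.

The terms linear in $\xi_j$, $j\in J$, give $-\sum\xi_j$, since $\partial f/\partial z_j(x)=1$. The terms quadratic in $y$ give the nondegenerate block $f_{yy}(x)$ of $Q$. Finally, for $i,l\in I_\varphi$, (2.1) gives
$$z_i\partial_i\,z_l\partial_l\Phi(a)=\varphi(a)\,\big(m_im_l+m_i\mathbf 1_{i=l}\big)+o(\Lambda).$$
The matrix in parentheses is positive definite, so this block of $Q$ is nondegenerate as well. The radii are powers of $t$, and therefore $\det Q=h_\gamma$. ∎

**Lemma 2.4.** *If $\gamma\ne\gamma'$ and $q_\gamma=q_{\gamma'}$, then $B_\gamma$ and $B_{\gamma'}$ have no common point outside $D$.*

**Proof.** Suppose $p$ is such a point. Then both arcs are centred at the same $x$. Choose representatives $(\varphi,a)$ and $(\varphi',a')$ compatible with one choice of the roots $z_i^{1/\kappa}(p)$.

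By Lemma 2.3, both $\varphi(p)-tf(p)-q_\gamma$ and $\varphi'(p)-tf(p)-q_\gamma$ are bounded. So $(\varphi-\varphi')(p)$ is bounded, and (G) forces $\varphi=\varphi'$. For $i\in I_\varphi$, the leading terms of $z_i^{1/\kappa}$ at $a$ and at $a'$ agree with those at $p$. By Lemma 2.1, $a=a'$. ∎

## 3. Proof of Proposition 0.1

### 3.1 Outline of the proof

Let $G^l$ be the $l$-th direct image of $E\otimes\mathcal E^{-tf}$ under $(U\cap Y)\times\mathbb G_m\to\mathbb G_m$. Put $G=G^n$, and let $G'$ be its germ at infinity in the coordinate $\tau$. We prove three statements.

**(A)** *$G^l=0$ for $l\ne n$, and $G$ is a period connection on $\mathbb G_m$, regular at $t=0$.*

**(B)** *$[\Psi_0(G)]^{(-1)^n}=P(Y)/P(Y')$, and $\mathrm{rk}\,G=\sum_\gamma r_\gamma$.*

**(C)** *$\sum_q\dim\Psi_q(G')=\mathrm{rk}\,G$, and $\big[\bigoplus_q\Psi_q(G')\big]=\prod_o\varepsilon_o$.*

Together with Lemma 1.1, they give Proposition 0.1.

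### 3.2 The deformation at $t=0$

Let $\pi:\tilde X\to X$ be the blow-up of $X''$, and let $\tilde f:\tilde X\to\mathbb P^1$ be the induced map. By (P1), $\pi$ is non-characteristic for $M$. Hence $\tilde M=\pi^*M\cong\pi^!M$ is the direct image of the connection $\pi^*E$.

Also by (P1), $\tilde f$ has no characteristic points on the fibre $\tilde f^{-1}(\infty)\cong X'$. Put $K=\tilde f_*\tilde M$. By Kashiwara's bound for the characteristic variety of a proper direct image [Ka], the cohomology modules of $K$ are connections near $\infty$. By base change, the fibre $K_\infty$ is $R\Gamma(U\cap X',E)$.

**Proof of (A).** The complement of $Y$ in $\tilde f^{-1}(\mathbb A^1)$ is $X''\times\mathbb A^1$. Both the $*$-restriction and the $!$-restriction of $\tilde M$ to it are pulled back from $X''$. Consequently $K|_{\mathbb A^1}$, $f_*(M|_Y)$ and $f_!(M|_Y)$ differ by complexes with constant cohomology.

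The Fourier transform of a constant module is supported at $t=0$. So these three complexes have the same Fourier transform on $\mathbb G_m$, and its cohomology modules are the $G^l$.

Since $Y$ is affine, $f_*$ is right exact and $f_!$ is left exact on holonomic modules. The Fourier transform is exact. Hence only $G^n$ is nonzero.

The Fourier transform of a holonomic module that is regular at infinity is a connection on $\mathbb G_m$, regular at $0$ [Ma, Chapter V]. By (B1) and (B2), $G$ is a period connection. ∎

**Proof of (B).** We first show that
$$[\Psi_0(G)]^{(-1)^n}=\frac{P(\mathbb A^1,K)}{P(K_\infty)},\qquad (-1)^n\,\mathrm{rk}\,G=\chi(\mathbb A^1,K)-\chi(K_\infty).\tag{3.1}$$
The left sides are the period determinant and Euler characteristic of the nearby cycles of the Fourier transform of $K$. All terms are multiplicative or additive in triangles. So it suffices to treat a single module $K$ that is a connection near $\infty$.

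Let $\lambda$ be the coordinate on $\mathbb A^1$. Extend $K\otimes\mathcal E^{-t\lambda}$ by direct image to $\mathbb P^1\times\mathbb G_m$, and let $\Xi(K)$ be its nearby cycles at $t=0$. By (N1), the nearby cycles of the Fourier transform are $R\Gamma(\mathbb P^1,\Xi(K))$. Again by (N1), $\Xi(K)$ equals $K$ on $\mathbb A^1$, and it equals $K\otimes\Xi(\mathcal O)$ near $\infty$.

Let $c$ be the $!$-restriction of $\Xi(\mathcal O)$ to $\infty$. We obtain a triangle
$$K_\infty\otimes c\longrightarrow R\Gamma(\mathbb P^1,\Xi(K))\longrightarrow R\Gamma(\mathbb A^1,K).$$
For $K=\mathcal O$ the middle term vanishes. So $c$ is the trivial period space placed in degree one, and (3.1) follows.

Return to $K=\tilde f_*\tilde M$. By (1.1),
$$P(\mathbb A^1,K)=P(Y)\,P(X'')\,(2\pi\mathrm i)^{\chi(X'',E)},\qquad P(K_\infty)=P(Y')\,P(X'')\,(2\pi\mathrm i)^{\chi(X'',E)}.$$
This gives the first assertion. Similarly $(-1)^n\mathrm{rk}\,G=\chi(Y,E)-\chi(Y',E)$, and Lemma 2.2 gives the second. ∎

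### 3.3 The deformation at $t=\infty$

For $q\in\tau^{-1}\mathbb C[\tau^{-1}]$, let $\mathcal M_q$ be the direct image on $X\times\mathbb G_m$ of the connection $E\otimes\mathcal E^{-tf-q}$. The coordinate on $\mathbb G_m$ is now $\tau$.

Fix $\gamma=(x,\varphi,a)$. Choose an affine neighbourhood $X_x\subset Y_{\mathbb C}$ of $x$ on which $u$ is étale, $u^{-1}(0)=\{x\}$, and $D$ is given by $\prod z_i=0$. Define
$$\mathcal W_\gamma=\{u=\tilde a(\tau)+\rho(\tau)\,\xi\}\subset X_x\times\mathbb A^1_\tau\times\mathbb A^n_\xi .$$
This is a smooth variety. Over $\tau\ne0$ it is $X_x\times\mathbb G_m$. Its fibre over $\tau=0$ is $W_\gamma=\mathbb A^n_\xi$. Let $\Xi_\gamma$ be the object $\Psi\mathcal M_{q_\gamma}$ formed on $\mathcal W_\gamma$. Write $\xi_J=\prod_{j\in J}\xi_j$.

**Lemma 3.1.** *The $\mathcal D$-module underlying $\Xi_\gamma$ is $\mathbb C[\xi,\xi_J^{-1}]^{r_\gamma}$, with connection*
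$$d+dg+\sum_{j\in J}A_{\gamma,j}\frac{d\xi_j}{\xi_j}.\tag{3.2}$$
*The map $H^*_c(W_\gamma,\Xi_\gamma)\to H^*(W_\gamma,\Xi_\gamma)$ is bijective. Both sides are concentrated in degree $n$ and have dimension $r_\gamma$.*

**Proof.** By (N2) we may work over $\hat{\mathcal O}=\mathbb C[\xi][[\tau]]$. All of $W_\gamma$ maps to $x$, so the formal decomposition at $x$ pulls back. We obtain the summand belonging to $\varphi$ and a complement.

On the first summand the connection is $d+d(\Phi-q_\gamma)+\sum_{i\in I}A_i\,dz_i/z_i$. For $j\in J$ we have $z_j=\tau^N\xi_j$. For $i\in I_\varphi$, $z_i$ is a monomial in $\tau$ times an element of $1+\tau\hat{\mathcal O}$.

By Lemma 2.3, a gauge transformation congruent to $1$ modulo $\tau$ turns the connection into (3.2) plus $B\,d\tau/\tau$. Here $B$ is constant and commutes with the $A_j$. The nearby cycles of this summand are therefore given by (3.2).

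We show that the complement has no nearby cycles. Adjoin the roots $\xi_j^{1/\kappa}$, $j\in J$, to $\hat{\mathcal O}$. The complement splits into summands indexed by $\varphi'\ne\varphi$. By (G), the exponent of such a summand is, up to a holomorphic term,
$$\varphi'-\varphi=\tau^{-c}\,\xi^{-\beta}\cdot\text{unit}.$$
Here $c\ge1$, $\beta\ge0$, and the unit is a nonzero constant modulo $\tau$.

Let $T$ be the lattice spanned by the basis in (0.2), multiplied by any negative power of $\tau\xi_J$. The operator $s\mapsto\nabla_{\tau\partial_\tau}(\tau^c\xi^\beta s)$ preserves the $\tau$-adic filtration of $T$. It acts on the graded pieces as a nonzero scalar, so it is bijective. Hence
$$T\subset\nabla_{\tau\partial_\tau}(\tau T).$$
This inclusion persists after summing over $\varphi'$ and averaging over the roots of unity. So the complement is a union of finitely generated $\hat{\mathcal O}$-modules satisfying it.

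Such a module lies in some step $V^\alpha$ of the Kashiwara–Malgrange filtration. By the inclusion it then lies in $V^{\alpha+1}$, and so in every step. Thus $\mathrm{gr}_V$ of the complement is zero.

Finally, triangularize the $A_j$ simultaneously and diagonalize $Q$. Then (3.2) is an iterated extension of $r_\gamma$ external products of the one-variable modules
$$\mathbb C[\xi^{\pm1}]\,\xi^\alpha e^{-\xi}\qquad\text{and}\qquad\mathbb C[\xi]\,e^{-\xi^2/2}.$$
Each is purely irregular at infinity, so its $!$- and $*$-extensions across infinity agree. Each has one-dimensional cohomology, in degree one. The Künneth formula and the five lemma finish the proof. ∎

**Proposition 3.2.** *There is an isomorphism of period spaces*
$$\bigoplus_q\Psi_q(G')\;\cong\;\bigoplus_\gamma H^n(W_\gamma,\Xi_\gamma).$$

**Proof.** For every $\gamma$ and every coordinate $u_l$, consider the ideal $(u_l-\tilde a_l,\rho_l)$ on $X_x\times\mathbb A^1$. Extend it to $X\times\mathbb A^1$ by taking the closure of its subscheme. Principalize these finitely many ideals. We obtain a smooth variety $\mathcal X$ and a projective map $\mathcal X\to X\times\mathbb A^1$, which is an isomorphism over $\tau\ne0$. By (N1) and (N3),
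$$\Psi_q(G')=H^n(\mathcal X,\Psi\mathcal M_q).$$

Above $X_x\times\mathbb A^1$, the functions $\xi_l$ belonging to $\gamma$ are morphisms to $\mathbb P^1$. Let $\mathcal W'_\gamma\subset\mathcal X$ be the open set where they are all finite. It is projective over $\mathcal W_\gamma$, and isomorphic to it over $\tau\ne0$. By (N1), the cohomology of $\Psi\mathcal M_{q_\gamma}$ on $\mathcal W'_\gamma$ is that of $\Xi_\gamma$, with or without compact supports.

Suppose $\gamma\ne\gamma'$ and $q_\gamma=q_{\gamma'}$. Then $\mathcal W'_\gamma\cap\mathcal W'_{\gamma'}$ does not meet $\tau=0$. Otherwise a general curve germ through a common point would give a Puiseux point of $B_\gamma\cap B_{\gamma'}$ outside $D$, contrary to Lemma 2.4.

For fixed $q$, consider extension by zero followed by restriction:
$$\bigoplus_{q_\gamma=q}H^n_c(W_\gamma,\Xi_\gamma)\longrightarrow\Psi_q(G')\xrightarrow{\ \mathrm{res}_q\ }\bigoplus_{q_\gamma=q}H^n(W_\gamma,\Xi_\gamma).$$
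By the disjointness just proved, the composite is diagonal. By Lemma 3.1 it is bijective. So $\mathrm{res}_q$ is surjective. On the other hand, (B) gives
$$\sum_q\dim\Psi_q(G')\le\mathrm{rk}\,G=\sum_\gamma r_\gamma .$$
Hence $\bigoplus_q\mathrm{res}_q$ is bijective.

By (B1) it respects the $F$-forms. It does not depend on $\mathcal X$, since two choices are dominated by a third. An element $\sigma\in\mathrm{Aut}(\mathbb C/k)$ carries $\mathcal W_\gamma$, with its coordinates $\xi$, to $\mathcal W_{\sigma\gamma}$. So the map commutes with $\sigma$ and respects the $k$-forms. ∎

**Proof of (C).** The dimension statement follows from Proposition 3.2 and (B). It remains to show that the arcs above a given $o$ contribute $\varepsilon_o$.

Let $\xi^0\in W_\gamma$ be the point with $\xi'=0$ and $\xi_j=1$ for $j\in J$. Let $V_\gamma$ be the space of constant vectors in (3.2). It has an intrinsic description. For the connection $\nabla-dg$, it consists of the sections that are flat in $\xi'$ and are sums of generalized eigenvectors of the $\xi_j\partial_j$ with eigenvalues in $\Sigma$.

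Evaluation identifies $V_\gamma$ with the fibre $\Xi_\gamma(\xi^0)$. We therefore have maps
$$\iota_\gamma:\Xi_\gamma(\xi^0)\to H^n(W_\gamma,\Xi_\gamma),\qquad s\mapsto s\,\frac{d\xi_1\wedge\dots\wedge d\xi_n}{\xi_J}.$$
Their sum commutes with $\mathrm{Aut}(\mathbb C/k)$.

Let $C$ be the product of Hankel contours in the $\xi_j$, $j\in J$, with a real form of the $\xi'$-space on which $Q$ is positive definite. The contours begin on the positive real axis. If $\sigma$ is an $F$-rational flat section of the dual connection, then $C\otimes\sigma$ is an $F$-rational rapid decay cycle. By (3.2),
$$\langle\sigma,s\rangle(\xi)=e^{g(\xi)+|J|}\Big\langle\sigma(\xi^0),\prod_{j\in J}\xi_j^{A_{\gamma,j}}s\Big\rangle .$$
The integrals of Hankel and Gauss give
$$\int_{C\otimes\sigma}\iota_\gamma(s)=\pm\,e^{|J|}\,\frac{(2\pi)^{(n-|J|)/2}}{\sqrt{h_\gamma}}\,\Big\langle\sigma(\xi^0),\prod_{j\in J}\Gamma^*(A_{\gamma,j})\,s\Big\rangle.\tag{3.3}$$

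The entire function $\Gamma^*$ vanishes only at the positive integers, and these are not in $\Sigma$. So the pairing (3.3) is nondegenerate. Since the cohomology has dimension $r_\gamma$, the map $\iota_\gamma$ is bijective, and the cycles $C\otimes\sigma$ span the $F$-form of homology.

The curve $\xi=\xi^0$ in $\mathcal W_\gamma$ is the arc $p_\gamma$. The formal decomposition in the proof of Lemma 3.1, together with (G), shows that $\mathcal M_{q_\gamma}$ is good along $\tau=0$ near $\xi^0$. By (N3),
$$\Xi_\gamma(\xi^0)=\Psi_0\big(p_\gamma^*E\otimes\mathcal E^{-tf\circ p_\gamma-q_\gamma}\big).$$
We have $tf\circ p_\gamma=tf(a)+|J|+o(1)$, and the constant term of this series is $c_\gamma+|J|$. Hence $\Xi_\gamma(\xi^0)$ is the tensor product of $E_\gamma$ with a line. That line has a generator compatible with $\mathrm{Aut}(\mathbb C/k)$, of period $e^{-c_\gamma-|J|}$. Therefore
$$\Big[\bigoplus_\gamma\Xi_\gamma(\xi^0)\Big]=\Big[\bigoplus_\gamma E_\gamma\Big]\prod_\gamma e^{-r_\gamma(c_\gamma+|J_\gamma|)}.$$
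Multiply by the determinants of (3.3). The factors $e^{r_\gamma|J_\gamma|}$ cancel, and the result is (0.1). ∎

## 4. Proof of Theorem 0.1

### 4.1 The product formula

Put $Y_d=X_d\setminus X_{d-1}$, and set
$$\Theta_d=\prod_{o\in Cr(f_d)}\varepsilon_o,\qquad m_d=\sum_{o\in Cr(f_d)}[k(o):k]\,\mu_o .$$
By definition $P(Y_0)=\Theta_0$ and $\chi(Y_0,E)=m_0$. Apply Proposition 0.1 and Lemmas 2.1 and 2.2 to each $X_d$. By induction,
$$P(Y_l)=\prod_{d\le l}\Theta_d^{(-1)^d},\qquad \chi(Y_l,E)=\sum_{d\le l}(-1)^dm_d .$$
Repeated use of (1.1) gives
$$P(U,E)=\prod_{l=0}^nP(Y_l)\,(2\pi\mathrm i)^{(n-l)\chi(Y_l,E)}.$$
There are $n-d+1$ indices $l\ge d$, and $\sum_{l\ge d}(n-l)=\binom{n-d+1}{2}$. The theorem follows. ∎

### 4.2 Proof of Corollary 0.1

(i) If $o\notin D$, then $\varepsilon_o$ depends on $E$ only through its rank and $\det E|_o$.

If $o\in D$, the formal isomorphism identifies the exponents, the residues and the arcs of $E$ and $E'$. By (G), distinct exponents have distinct polar parts along $p_\gamma$. So the $F$-form of $E_\gamma$ is that of the $\varphi$-part of the Stokes-graded local system. Thus $\bigoplus E_\gamma\cong\bigoplus E'_\gamma$ as period spaces. All factors in Theorem 0.1 agree.

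(ii) Tensoring with $V$ leaves the arcs unchanged. It replaces $E_\gamma$ by $E_\gamma\otimes V_x$ and $A_{\gamma,j}$ by $A_{\gamma,j}\otimes1$. By Lemma 2.1, the $k$-form of $\bigoplus E_\gamma$ is a $k(o)$-space of dimension $\mu_o$. Choosing a $k(o)$-basis of $V|_o$, we get
$$\Big[\bigoplus E_\gamma\otimes V_x\Big]=\Big[\bigoplus E_\gamma\Big]^s\nu_o(V)^{\mu_o}.$$
All other terms in Theorem 0.1 are raised to the power $s$. ∎

### 4.3 An example

The following case checks the normalizations. Let $E$ be the connection on $\mathbb G_m$ with period function $z^\alpha e^{-z}$, where $\alpha\in k\cap\Sigma$ and $e^{2\pi\mathrm i\alpha}\in F$. Take $X=\mathbb P^1$ and $f=1/(z-1)$.

- The point $X_0=\{1\}$ gives $\varepsilon_1=e^{-1}$.
- At $0$ the normalized coordinate is $-z$. There is one arc, and $\varepsilon_0=e^{\pi\mathrm i\alpha}\Gamma^*(\alpha)$.
- At $\infty$ use $f$ as coordinate, so that $\varphi=-1/f$. The arcs are $f=\pm t^{-1/2}$, with $h_\gamma=\pm2$ and $c_\gamma=0$. Hence $\varepsilon_\infty=2\pi\mathrm i\,e^{-2}e^{\pi\mathrm i\alpha}$.

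Here $w=1$, and Theorem 0.1 gives
$$P(\mathbb G_m,E)=2\pi\mathrm i\,\frac{\varepsilon_1^2}{\varepsilon_0\,\varepsilon_\infty}=\Gamma^*(\alpha)^{-1},$$
in agreement with Hankel's integral.
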